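\documentclass[11pt]{amsart}
\usepackage[textwidth=400pt,marginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremX}{Theorem}
\renewcommand{\thetheoremX}{\Alph{theoremX}}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\newtheorem{remark}[theorem]{Remark}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Qbar{\overline{\Q}}
\def\Z{\mathbb{Z}}
\def\PP{\mathbb{P}}
\def\LL{\mathbb{L}}
\def\O{\mathcal{O}}
\def\X{\mathcal{X}}
\def\fX{\mathfrak{X}}
\def\m{\mathfrak{m}}
\def\fh{\mathfrak{h}}
\def\eps{\varepsilon}
\def\Fil{\mathrm{Fil}}
\def\Gr{\mathrm{Gr}}
\def\DR{\mathrm{DR}}
\def\hDR{\widehat{\DR}}
\def\ch{\mathrm{ch}}
\def\CH{\mathrm{CH}}
\def\Ext{\mathrm{Ext}}
\def\Spec{\mathrm{Spec}}
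\def\Res{\mathrm{Res}}
\def\Crit{\mathrm{Crit}}
\def\prim{\mathrm{prim}}
\def\fib{\mathrm{fib}}
\def\ob{\mathrm{ob}}
\def\tg{\widetilde{\gamma}}

\begin{document}

\title{Locked Hodge classes and deformations of cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study when an algebraic class deforms over an Artinian base $R/I$.
Remaining a Hodge class is not enough: the $(p-i,p+i)$-piece must lie in $I^i$ for every $i$.
This stronger condition is also sufficient for codimension two classes on $4$-folds with $H^3(\O)=0$, and in every codimension for complete intersection bases over $\Qbar$.

We disprove the first-order variational Hodge conjecture, by an explicit example on the Fermat $4$-fold of each degree at least $6$.
On a Calabi-Yau $4$-fold, an algebraic class deforms over all Artinian subschemes of its Hodge locus exactly when that locus is smooth.

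We give a negative solution to Bloch's problem on semiregular representatives.
There is a sextic $4$-fold with an algebraic class that is not a linear combination of Chern characters of semiregular perfect complexes.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about deforming algebraic cycles along with the ambient variety.
If a cycle deforms, then its class remains a Hodge class.
Grothendieck's variational Hodge conjecture \cite{Gro} predicts a converse over smooth bases.
The infinitesimal study of this conjecture has raised two basic questions.
\begin{enumerate}
\item[(Q1)] (First-order variational Hodge conjecture, as formulated in \cite[\S1]{BF1}) Suppose that an algebraic class remains Hodge along a first-order deformation. Does some cycle representing the class deform in that direction?
\item[(Q2)] (Bloch's problem \cite[\S7]{Blo}) Do algebraic classes have semiregular representatives, up to multiples and powers of the polarization?
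\end{enumerate}
We show that both answers are negative, even if perfect complexes and rational linear combinations are allowed.

Our starting point is Park's theorem that moduli of perfect complexes on Calabi-Yau $4$-folds carry {\em locked} $(-2)$-shifted symplectic forms, whose underlying function is the $(0,4)$-piece of $\ch_2$ \cite[Thm.~D]{Park}.
It suggests that the $(0,4)$-piece of a class that deforms should vanish to {\em twice} the order required by the Hodge condition.

To state the result, let $k$ be $\C$ or $\Qbar$.
Let $\X\to B$ be a smooth projective family of connected $n$-folds over a smooth $k$-variety, let $X$ be the fiber over $b\in B(k)$, and let $(R,\m)$ be the completed local ring of $B$ at $b$.
A class $\gamma\in H^{2p}_{\DR}(X/k)$ has a unique horizontal extension
\[\tg\in H^{2p}:=H^{2p}_{\DR}(\X_R/R).\]
For an $\m$-primary ideal $I$, we write $A:=R/I$ and $X_A:=\X\times_B\Spec(A)$.

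\begin{definition*}[Locked classes]
We say that $\gamma$
\begin{itemize}
\item is {\em Hodge over $A$} if $\tg\in \Fil^pH^{2p}+I\cdot H^{2p}$;
\item is {\em $I$-locked} if $\tg\in \sum_{i\geq0} I^i\cdot\Fil^{p-i}H^{2p}$;
\item {\em lifts to $X_A$} if $\gamma=\ch_p(z|_X)$ for some $z\in K_0(X_A)_\Q$.
\end{itemize}
\end{definition*}

Here $K_0$ is the Grothendieck group of perfect complexes.
In particular, $\gamma$ lifts if it is a rational combination of classes of subschemes that extend flatly over $A$.

\begin{theoremX}[Lifting criterion, Prop.~\ref{Prop:Nec}, Thm.~\ref{Thm:Suff}]\label{Thm_A}
If $\gamma$ lifts to $X_A$, then it is $I$-locked.
Conversely, an $I$-locked algebraic class lifts to $X_A$ in each of the following cases:
\begin{enumerate}
\item[(a)] $k=\Qbar$ and $A$ is a complete intersection;
\item[(b)] $k=\C$, $n=4$, $p=2$, and $H^3(X,\O_X)=0$.
\end{enumerate}
\end{theoremX}

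There are three applications:
\begin{enumerate}
\item (First order) We construct explicit counterexamples to (Q1) (Theorem \ref{Thm_B}).
\item (Hodge loci) We find all infinitesimal deformations of a Calabi-Yau $4$-fold to which a given algebraic class lifts (Theorem \ref{Thm_C}).
\item (Semiregularity) We construct counterexamples to (Q2) in every possible dimension and codimension (Theorem \ref{Thm_D}).
\end{enumerate}
The counterexamples use only the first assertion of Theorem \ref{Thm_A}.
They do not contradict Grothendieck's conjecture over smooth bases, or its equivalent form over $k[[t]]$ \cite[Conj.~1.4]{BEK}. That conjecture is not settled here.

\subsection*{Locked classes}

The powers of $I$ have a simple origin.
A vector bundle on $X_A$ extends to the nearby fibers as a $C^\infty$ bundle, with a connection whose curvature has $(0,2)$-part in $I$.
The $(p-i,p+i)$-part of the Chern-Weil form contains at least $i$ such factors.
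In the language of \cite{Park}, a complex on a family of Calabi-Yau $4$-folds over $A$ pulls the locked symplectic form back to a locked $2$-form on $\Spec(A)\to B$, and the underlying function of such a form lies in $I^2$.
This explains the name. The proofs below do not use symplectic geometry.

The tools behind Theorem \ref{Thm_A} are known: the infinitesimal Hodge filtration \cite{Har,Bhatt}, and Goodwillie's theorem \cite{Goo2} in the motivic form of Elmanto-Morrow \cite{EM}.
Goodwillie's theorem was applied to deformations of cycles in \cite{BEK,Mor,Pri}.
Theorem \ref{Thm_A} is a finite-level counterpart of two earlier results.
\begin{enumerate}
\item (Formal) Bloch-Esnault-Kerz \cite{BEK} and Morrow \cite{Mor} lift a class to all orders when it is Hodge over the whole formal disc, assuming that the ground field is algebraic over $\Q$ or that Chow-K\"unneth projectors exist. Such a class is $(t^N)$-locked for all $N$, so the extra condition is invisible there.
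\item (Milnor) Green-Griffiths \cite{GG} show that over $\Qbar$ the first-order Hodge condition suffices for a lift to Milnor $K$-cohomology. As pointed out in \cite{BEK}, the Milnor model computes $K$-theory only as a pro-system.
\end{enumerate}
Our main new point is that the extra condition can fail for algebraic classes.

\subsection*{First-order counterexamples}

Let $\C[\eps]$ be the ring of dual numbers.

\begin{theoremX}[Failure at first order, Thm.~\ref{Thm:Fermat}]\label{Thm_B}
Let $d\geq 6$ and consider
\[X_\eps:=\left\{x_0^d+\cdots+x_5^d+\eps\, x_0^2\big(x_1^{d-2}+x_2^{d-2}+x_3^{d-2}\big)=0\right\}\subseteq\PP^5_{\C[\eps]}.\]
There is a rational combination of planes in the Fermat $4$-fold whose class is Hodge over $\C[\eps]$ but does not lift to $X_\eps$.
\end{theoremX}

The bound on $d$ is optimal: for $4$-folds of degree $d\leq5$ in $\PP^5$, an algebraic class in $H^4$ that is Hodge over an Artinian base always lifts (Corollary \ref{Cor:LowDeg}).
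The failure also occurs over a {\em reduced} base, the union of three lines, although the class lifts along each line (Corollary \ref{Cor:Axes}).

Singular and non-reduced Hodge loci have been studied in \cite{Mac,Mov,DV,Klo}, and the cubic term that we compute is closely related to Maclean's second-order invariant \cite{Mac}.
That invariant obstructs extending a tangent vector of the Hodge locus to second order.
Here the cubic term obstructs cycles already at {\em first} order.

\subsection*{Hodge loci of Calabi-Yau $4$-folds}

Let $X$ be a complex projective $4$-fold with $K_X\simeq\O_X$ and $H^i(X,\O_X)=0$ for $0<i<4$.
Take a family whose Kodaira-Spencer map at $b$ is surjective, and a generator $\Omega$ of $\Fil^4H^4$.
For an algebraic class $\gamma\in H^4_{\DR}(X)$, consider the superpotential
\[W:=\langle\tg,\Omega\rangle\in R.\]
The Hodge locus of $\gamma$ is cut out by $W$ and its partial derivatives.

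\begin{theoremX}[Calabi-Yau $4$-folds, Thm.~\ref{Thm:CY}]\label{Thm_C}\
\begin{enumerate}
\item The class $\gamma$ lifts to $X_{R/I}$ if and only if $W\in I^2$.
\item The class $\gamma$ lifts over every Artinian subscheme of its Hodge locus supported at $b$ if and only if the Hodge locus is smooth at $b$.
\end{enumerate}
\end{theoremX}

Park, following an expectation of Thomas, proposed to view moduli of complexes as Lagrangians in the $(-1)$-shifted symplectic space $\Crit(W)$ \cite{Park}.
The class of $W$ in $R/I^2$ is the pullback of Joyce's d-critical structure on $\Crit(W)$ \cite{Joy}.
So Theorem \ref{Thm_C} says that {\em the d-critical structure of the Hodge locus is the complete obstruction to lifting the class}.
In particular, the first-order directions in which $\gamma$ lifts are cut out by a cubic equation, and need not form a linear space (Corollary \ref{Cor:Cone}).

\subsection*{Semiregular representatives}

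Semiregular subschemes \cite{Blo} and perfect complexes \cite{BF2,Pri} deform whenever their classes remain Hodge.
They are the main tool for the variational Hodge conjecture; see \cite{BKP,Mar,Per} for recent work.
The class in Theorem \ref{Thm_B} is a combination of planes, which are semiregular, so (Q2) needs a different example.

\begin{theoremX}[Non-existence of semiregular representatives, Thm.~\ref{Thm:SR}]\label{Thm_D}
Let $Y$ be any connected smooth complex projective variety, for instance a point.
There is a smooth sextic $4$-fold $X\subseteq\PP^5$, with hyperplane class $h$, such that:
\begin{enumerate}
\item the Hodge classes in $H^4(X,\Q)$ form a $2$-dimensional space $\Q h^2\oplus\Q\gamma$, and $\gamma$ is algebraic;
\item the Chern character of every semiregular perfect complex on $X\times Y$ lies in $\Q[h]\otimes H^*(Y,\Q)$, and so does the class of every semiregular local complete intersection subscheme.
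\end{enumerate}
\end{theoremX}

Take $Y=\PP^{n-4}$.
Then for all $2\leq p\leq n-2$, semiregular classes fail to span the algebraic classes of codimension $p$ on an $n$-fold.
For the remaining $p$, algebraic classes are polynomials in divisors, so they are spanned by Chern characters of line bundles, which are semiregular.

The sextic $X$ is the preimage of a special cubic $4$-fold under the map $x_i\mapsto x_i^2$.
We find one first-order deformation along which {\em all} Hodge classes on $X$ remain Hodge, while $\gamma$ is not locked.

\subsection*{Notation and conventions}

We write $\Fil^\bullet$ for Hodge filtrations, $\langle-,-\rangle$ for the Poincar\'e pairing, and $I^r:=R$ for $r\leq0$.
An {\em algebraic class} is a rational combination of cycle classes.
Over $\C$ we identify de Rham and Betti cohomology and suppress powers of $2\pi i$, which affect none of our conditions.
From \S\ref{Sec:CY} on, $k=\C$.

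\section{Locked classes}\label{Sec:Locked}

In this section we prove Theorem \ref{Thm_A}. There are three steps:
\begin{enumerate}
\item locked classes are those that come from the infinitesimal Hodge filtration (\S\ref{ss:Inf});
\item Chern characters on $X_A$ come from this filtration (\S\ref{ss:Nec});
\item the obstruction to lifting is detected by this filtration (\S\ref{ss:Suff}).
\end{enumerate}

Throughout this section, $\X\to B$, $X$, $R$ and $A=R/I$ are as in the introduction.

\subsection{The infinitesimal Hodge filtration}\label{ss:Inf}

The relative Hodge cohomology groups of $\X_R/R$ are free and commute with base change, and the Hodge-to-de Rham spectral sequence degenerates \cite[Thm.~5.5]{Del}.
For $q\in\Z$, put
\[L^qH^j:=\sum_{i\geq0}I^i\cdot\Fil^{q-i}H^j.\]
Thus $\gamma$ is $I$-locked when $\tg\in L^pH^{2p}$.

\begin{lemma}[Periods]\label{Lem:Periods}
A class $\gamma\in H^{2p}_{\DR}(X/k)$ is $I$-locked if and only if
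\[\big\langle\tg,\ \Fil^{n-p+i}H^{2n-2p}\big\rangle\subseteq I^i\quad\text{for all }i\geq1.\]
\end{lemma}

\begin{proof}
Choose a basis of $H^{2p}$ adapted to the Hodge filtration.
A vector lies in $L^pH^{2p}$ if and only if its coordinates of level $p-i$ lie in $I^i$ for all $i\geq 1$.
The coordinate functionals of level at most $p-i$ span the annihilator of $\Fil^{p-i+1}H^{2p}$, which is $\Fil^{n-p+i}H^{2n-2p}$.
\end{proof}

Let $\fX$ be the formal completion of $\X$ along $X$.
Write $\Omega^\bullet_{\fX}$ and $\Omega^\bullet_{\fX/R}$ for its completed de Rham complexes over $k$ and over $R$.
They have subcomplexes $L^q$ given in degree $m$ by
\[L^q\Omega^m_{\fX}:=I^{q-m}\Omega^m_{\fX},\qquad L^q\Omega^m_{\fX/R}:=I^{q-m}\Omega^m_{\fX/R}.\]

\begin{lemma}[Relative cohomology]\label{Lem:Rel}
The map $H^j(\fX,L^q\Omega^\bullet_{\fX/R})\to H^j$ is injective, with image $L^qH^j$.
\end{lemma}

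\begin{proof}
By flatness and freeness of Hodge cohomology, the stupid filtration on $L^q\Omega^\bullet_{\fX/R}$ has $E_1$-terms $I^{q-m}\cdot H^{j-m}(\Omega^m_{\fX/R})$.
These inject into the $E_1$-terms for $\Omega^\bullet_{\fX/R}$, whose spectral sequence degenerates.
Hence the first spectral sequence degenerates too, the map is injective, and the image has graded pieces $I^{q-m}\cdot\Gr^mH^j$.
The image contains $L^qH^j$, because $I^{q-m}\Omega^{\geq m}_{\fX/R}\subseteq L^q\Omega^\bullet_{\fX/R}$.
These two submodules have the same graded pieces, so they are equal.
\end{proof}

\begin{proposition}[Locked classes via absolute forms]\label{Prop:Abs}
A class $\gamma$ is $I$-locked if and only if it lies in the image of the restriction map
\[H^{2p}(\fX,L^p\Omega^\bullet_{\fX})\to H^{2p}_{\DR}(X/k).\]
\end{proposition}

\begin{proof}
Filter $L^q\Omega^\bullet_\fX$ by the number of differentials coming from the base.
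The $a$-th graded piece is $\Omega^a_R\otimes_R L^{q-a}\Omega^{\bullet}_{\fX/R}[-a]$.
By Lemma \ref{Lem:Rel}, we get spectral sequences
\[E_1^{a,j}(q)=\Omega^a_R\otimes_R L^{q-a}H^j\ \Longrightarrow\ H^{a+j}(\fX,L^q\Omega^\bullet_\fX),\]
where $d_1$ is the Gauss-Manin connection \cite{KO}.
So $E_2^{0,2p}(p)$ consists of the horizontal sections of $L^pH^{2p}$.
The restriction map in the statement is the edge map followed by reduction modulo $\m$.
This proves the ``if'' part.

For the ``only if'' part, it suffices to show that the spectral sequences degenerate at $E_2$.
We use Deligne's argument \cite{Del}.
The class $\lambda\in H^2(\fX,\Omega^{\geq1}_\fX)$ of a relatively ample line bundle gives maps $E_r^{a,j}(q)\to E_r^{a,j+2}(q+1)$ that commute with the differentials.
The hard Lefschetz isomorphism $\lambda^i:H^{n-i}\to H^{n+i}$ maps $\Fil^q$ onto $\Fil^{q+i}$, hence $L^q$ onto $L^{q+i}$.
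Therefore $E_2^{a,\bullet}:=\bigoplus_qE_2^{a,\bullet}(q)$ satisfies hard Lefschetz for each $a$.

Assume that $E_r=E_2$ for some $r\geq2$, and let $x\in E_r^{a,n-i}$ be primitive, so that $\lambda^{i+1}x=0$.
Then $d_rx\in E_r^{a+r,n-i-r+1}$ is killed by $\lambda^{i+1}$.
But $\lambda^{i+r-1}$ is injective on this group and $i+r-1\geq i+1$, so $d_rx=0$.
By the Lefschetz decomposition, $d_r=0$.
\end{proof}

\subsection{Chern characters}\label{ss:Nec}

For a $k$-scheme $T$, let $\hDR(T/k)$ be the global sections of its Hodge-completed derived de Rham complex.
It is functorial in $T$, has graded pieces $R\Gamma(T,\Lambda^q\LL_{T/k})[-q]$, and is the usual filtered de Rham complex when $T$ is smooth.
We recall the following from \cite[\S4]{Bhatt} (see also \cite[VIII.2]{Ill}).

Let $T\subseteq P$ be a closed embedding into a smooth $k$-scheme, with ideal $J$ and formal completion $\widehat P$.
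There is a filtered map, natural in the pair $(T,P)$,
\begin{equation}\label{Eq:Comp}
\Fil^q\hDR(T/k)\to R\Gamma\big(\widehat{P},\,J^{q-\bullet}\Omega^\bullet_{\widehat P}\big).
\end{equation}
It is an equivalence if $T$ is a local complete intersection.
In general it is an equivalence on $\Gr^0$, and on $\Gr^1$ it is induced by the truncation
$\LL_{T/k}\to\tau^{\geq-1}\LL_{T/k}\simeq[J/J^2\to\Omega^1_P|_T]$.
For the pair $(X_A,\X)$, the target of \eqref{Eq:Comp} is $R\Gamma(\fX,L^q\Omega^\bullet_\fX)$.

\begin{proposition}[Necessity]\label{Prop:Nec}
If $\gamma$ lifts to $X_A$, then $\gamma$ is $I$-locked.
\end{proposition}

\begin{proof}
Since $X_A$ is projective, $K_0(X_A)$ is generated by vector bundles.
Since $1-[\O(1)]$ is nilpotent, $[\O(-1)]$ is a polynomial in $[\O(1)]$, so globally generated bundles suffice.
Locked classes form a vector space, so we may assume that $\gamma=\ch_p(V|_X)$ for a globally generated bundle $V$ on $X_A$.

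Then $V$ is the pullback of the universal quotient bundle along a map $g:X_A\to\mathbb{G}$ to a Grassmannian.
The class $\ch_p$ of the universal bundle lies in $H^{2p}(\mathbb{G},\Omega^{\geq p}_{\mathbb{G}})$.
Consider its image under
\[H^{2p}(\mathbb{G},\Omega^{\geq p}_{\mathbb{G}})\xrightarrow{g^*}H^{2p}\big(\Fil^p\hDR(X_A/k)\big)\xrightarrow{\eqref{Eq:Comp}}H^{2p}(\fX,L^p\Omega^\bullet_\fX).\]
By naturality for the map of pairs $(X,X)\to(X_A,\X)$, this image restricts to $\gamma$ on $X$.
Proposition \ref{Prop:Abs} completes the proof.
\end{proof}

\subsection{Lifting locked classes}\label{ss:Suff}

We use the motivic complexes $\Q(p)(T)$ of Elmanto-Morrow.
For a quasi-compact quasi-separated $\Q$-scheme $T$, they have the following properties \cite[Thm.~1.1, Thm.~1.6]{EM}:
\begin{enumerate}
\item[(M1)] $H^{2p}(\Q(p)(T))$ is naturally the Adams eigenspace $K_0(T)^{(p)}_\Q$.
\item[(M2)] There is a natural trace map $\Q(p)(T)\to\Fil^p\hDR(T/\Q)$, whose fiber is a cdh sheaf. In particular, the fiber is invariant under nilpotent thickenings.
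\end{enumerate}
The trace map is the weight $p$ part of the Chern character to negative cyclic homology.
For smooth projective $X$, it induces the de Rham Chern character on $K_0(X)^{(p)}_\Q\simeq\CH^p(X)_\Q$, up to a non-zero constant \cite{Wei}.
We also use that the {\em unfiltered} complex $\hDR$, over $\Q$ or over $k$, is invariant under nilpotent thickenings (\cite{Goo1,Bhatt}; see also \cite[\S1.2]{EM}).

\begin{theorem}[Sufficiency]\label{Thm:Suff}
In cases {\rm(a)} and {\rm(b)} of Theorem \ref{Thm_A}, every $I$-locked algebraic class lifts to $X_A$.
\end{theorem}

\begin{proof}
Choose $z\in K_0(X)^{(p)}_\Q$ with $\ch_p(z)=\gamma$.
For $K\in\{\Q,k\}$, put
\begin{align*}
P_K&:=\fib\big(\Fil^p\hDR(X_A/K)\to\Fil^p\hDR(X/K)\big),\\
P_L&:=\fib\big(R\Gamma(\fX,L^p\Omega^\bullet_\fX)\to R\Gamma(X,\Omega^{\geq p}_{X/k})\big).
\end{align*}
By (M1) and (M2), the obstruction to lifting $z$ to $K_0(X_A)^{(p)}_\Q$ is a class $o\in H^{2p+1}(P_\Q)$, the boundary of the trace of $z$.
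We have maps $P_\Q\to P_k\to P_L$.
Up to a non-zero constant, the image of $o$ in $H^{2p+1}(P_L)$ is the boundary of
\[\gamma\in H^{2p}(X,\Omega^{\geq p}_{X/k})\subseteq H^{2p}_{\DR}(X/k).\]
It vanishes by Proposition \ref{Prop:Abs}.
So it remains to prove that
\begin{equation}\label{Eq:Inj}
H^{2p+1}(P_\Q)\to H^{2p+1}(P_k)\to H^{2p+1}(P_L)
\end{equation}
are both injective.

(a) Since $\LL_{\Qbar/\Q}\simeq0$, we have $P_\Q\simeq P_k$.
Since $X_A$ is a local complete intersection, we have $P_k\simeq P_L$.

(b) The unfiltered versions of $P_\Q$ and $P_\C$ vanish by nil-invariance.
That of $P_L$ vanishes by the formal Poincar\'e lemma.
Hence $P_\star\simeq N_\star[-1]$ for $\star\in\{\Q,\C,L\}$, where $N_\star$ is defined in the same way from the quotients $\Fil^0/\Fil^2$ and $L^0/L^2$.
The maps \eqref{Eq:Inj} become
\[H^4(N_\Q)\to H^4(N_\C)\to H^4(N_L).\]
It suffices to show that the fibers of both maps of complexes have vanishing $H^4$.

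The transitivity triangle of cotangent complexes for $\Q\to\C$ gives
\[\fib(N_\Q\to N_\C)\simeq R\Gamma(X_A,\m\O_{X_A})\otimes_\C\Omega^1_{\C/\Q}[-1].\]
The sheaf $\m\O_{X_A}$ is an iterated extension of copies of $\O_X$, so its $H^3$ vanishes by assumption.
Next, the description of \eqref{Eq:Comp} on $\Gr^0$ and $\Gr^1$ gives
\[\fib(N_\C\to N_L)\simeq R\Gamma(X_A,\tau^{\leq-2}\LL_{X_A/\C})[-1].\]
Since $X_A$ has dimension $4$, this complex lies in degrees at most $3$.
\end{proof}

\begin{corollary}[No $(0,4)$-piece]\label{Cor:LowDeg}
Let $X$ be a complex $4$-fold with $H^3(X,\O_X)=H^4(X,\O_X)=0$, for example a smooth hypersurface of degree at most $5$ in $\PP^5$.
An algebraic class of codimension two lifts to $X_A$ if and only if it is Hodge over $A$.
\end{corollary}

\begin{proof}
We have $\Fil^1H^4=H^4$, so $L^2H^4=\Fil^2H^4+I\cdot H^4$.
\end{proof}

\section{Calabi-Yau $4$-folds}\label{Sec:CY}

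In this section we prove Theorem \ref{Thm_C}.

Throughout this section, $X$, $\gamma$, $\Omega$ and $W$ are as in that theorem, and $t_1,\dots,t_s$ are coordinates on $R$.
Families with surjective Kodaira-Spencer map exist, because deformations of $X$ are unobstructed \cite{Tian,Tod} and $H^2(X,\O_X)=0$.
Every deformation of $X$ over a local Artinian $\C$-algebra has the form $X_{R/I}$, after multiplying $B$ by an affine space.

\subsection{The superpotential as an obstruction}

Contraction with $\Omega$ identifies $H^1(X,T_X)$ with $H^{3,1}(X)$.
By Nakayama's lemma, $\Fil^3H^4$ is generated by $\Omega$ and the derivatives $\nabla_{\partial_i}\Omega$.
Since $\tg$ is horizontal, $\langle\tg,\nabla_{\partial_i}\Omega\rangle=\partial_iW$.
Hence the ideal of the Hodge locus is
\[\fh:=\langle\tg,\Fil^3H^4\rangle=(W,\partial_1W,\dots,\partial_sW).\]
In particular $W\in\m^2$.

\begin{theorem}[Calabi-Yau $4$-folds]\label{Thm:CY}\
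\begin{enumerate}
\item The class $\gamma$ lifts to $X_{R/I}$ if and only if $W\in I^2$.
\item The class $\gamma$ lifts to $X_{R/I}$ for every $\m$-primary ideal $I\supseteq\fh$ if and only if $R/\fh$ is regular.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By Theorem \ref{Thm_A}(b) and Lemma \ref{Lem:Periods}, $\gamma$ lifts if and only if $\fh\subseteq I$ and $W\in I^2$.
The second condition implies the first, since derivations map $I^2$ into $I$.

(2) By the formal splitting lemma, there are coordinates $(u,v)$ with
\[W=u_1^2+\cdots+u_\rho^2+W'(v),\qquad W'\in(v)^3.\]
If $W'=0$, then $\fh=(u)$, so $R/\fh$ is regular and $W\in\fh^2$. Thus $\gamma$ lifts for every $I\supseteq\fh$.

Otherwise $W'$ has finite order $r\geq3$.
Then $R/\fh$ is the quotient of $\C[[v]]$ by a non-zero ideal contained in $(v)^2$, so it is not regular.
The ideal $I:=(u)+(v)^{r-1}$ contains $\fh$.
Modulo $(u)$ we have $I^2=(v)^{2r-2}$, and $2r-2>r$.
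So $W\notin I^2$, and $\gamma$ does not lift to $X_{R/I}$.
\end{proof}

\begin{corollary}[The cubic cone]\label{Cor:Cone}
Write $W=W_2+W_3+\cdots$ as a sum of homogeneous terms.
The class $\gamma$ lifts along $\xi\in T_bB$ if and only if $\xi$ lies in the kernel of the quadratic form $W_2$ and $W_3(\xi)=0$.
It remains Hodge along $\xi$ if and only if the first condition holds.
\end{corollary}

\begin{proof}
We may assume $\xi=\partial_1$, so that $I=(t_1^2,t_2,\dots,t_s)$.
Then $\fh\subseteq I$ means that the coefficients of all $t_1t_j$ in $W$ vanish.
The condition $W\in I^2$ requires in addition that the coefficient of $t_1^3$ vanishes.
\end{proof}

\section{Fermat hypersurfaces}\label{Sec:Fermat}

In this section we prove Theorem \ref{Thm_B}.
We first turn Proposition \ref{Prop:Nec} into a test on polynomials (\S\ref{ss:Res}), and then apply it to Fermat $4$-folds (\S\ref{ss:Ex}).

\subsection{Residues}\label{ss:Res}

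Let $F\in\C[x_0,\dots,x_5]$ be a form of degree $d$ that defines a smooth $4$-fold $X$, and let $J_F$ be its Jacobian ideal.
For a form $P$ of degree $(q+1)d-6$, write
\[[P]:=\Res\,\frac{P\,\omega}{F^{q+1}}\in H^4_\prim(X,\C),\qquad \omega:=\sum_i(-1)^ix_i\,dx_0\cdots\widehat{dx_i}\cdots dx_5.\]
We recall Griffiths' results \cite{Gri} (see \cite[Ch.~6]{Voi}).
\begin{enumerate}
\item[(G1)] For $0\leq q\leq4$, the map $P\mapsto[P]$ is onto $\Fil^{4-q}H^4_\prim$, and $[P]\in\Fil^{5-q}$ if and only if $P\in J_F$.
\item[(G2)] We have $q\,[Q\,\partial_iF]=[\partial_iQ]$ for $Q$ of degree $qd-5$.
\item[(G3)] Along a pencil $F+tG$, the Gauss-Manin connection is computed by differentiating under the residue. So the horizontal extension of $[P]$ lies in $\Fil^{4-q}$ modulo $t^2$ if and only if $PG\in J_F$.
\end{enumerate}
We write $X_\eps(G):=\{F+\eps G=0\}$ for the first-order deformation given by the ideal $(t^2)$.

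\begin{lemma}[Cubic test]\label{Lem:Test}
Let $\gamma=[P_\gamma]$ with $\deg P_\gamma=3d-6$, and let $\deg G=d$.
\begin{enumerate}
\item The class $\gamma$ is Hodge along $X_\eps(G)$ if and only if $P_\gamma G\in J_F$.
\item If $\langle\gamma,[PG^3]\rangle\neq0$ for some $P$ of degree $d-6$, then $\gamma$ does not lift to $X_\eps(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) is (G3).
For (2), the class $\Omega_t:=\Res\big(P\omega/(F+tG)\big)$ is a section of $\Fil^4$, and
\begin{equation}\label{Eq:Taylor}
\langle\tg,\Omega_t\rangle=\sum_{q\geq0}(-t)^q\langle\gamma,[PG^q]\rangle.
\end{equation}
This series does not lie in $(t^2)^2=(t^4)$.
Now apply Lemma \ref{Lem:Periods} and Proposition \ref{Prop:Nec}.
\end{proof}

For the Fermat polynomial $F=\sum x_i^d$, we have $J_F=(x_0^{d-1},\dots,x_5^{d-1})$.
The group $\mu_d^6$ acts on $X$, and $[x^a]$ lies in the eigenspace $V_\alpha\subseteq H^4_\prim(X,\C)$ of the character $\alpha=a+(1,\dots,1)\in(\Z/d)^6$.
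We use the following facts \cite{Shi,Ran}; for (F3) see also \cite{Aok}.
\begin{enumerate}
\item[(F1)] Each non-zero $V_\alpha$ is spanned by a single $[x^a]$ with $0\leq a_i\leq d-2$, and has pure Hodge type. The pairing between $V_\alpha$ and $V_{\alpha'}$ is perfect if $\alpha'=-\alpha$, and zero otherwise.
\item[(F2)] The sum $V(\alpha)$ of the $V_{u\alpha}$, for $u\in(\Z/d)^\times$, is defined over $\Q$. A non-zero rational class in $V(\alpha)$ has a non-zero component in each $V_{u\alpha}$.
\item[(F3)] Divide $\{0,\dots,5\}$ into three pairs $\{i,j\}$, and suppose that $\alpha_i+\alpha_j=0$ for each pair. Then $V(\alpha)$ lies in the span of the planes given by three equations $x_i=\zeta_{ij}x_j$, with $\zeta_{ij}^d=-1$.
\end{enumerate}
Moreover, (G2) with $q=3$ gives the reduction formula
\begin{equation}\label{Eq:Red}
[x_0^d\,x^a]=\frac{a_0+1}{3d}\,[x^a]\qquad\text{for }\deg x^a=3d-6.
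\end{equation}

\subsection{The counterexamples}\label{ss:Ex}

Throughout this subsection, $X$ is the Fermat $4$-fold of degree $d\geq6$, and
\[\beta:=(1,-1,-1,-1,1,1),\qquad G:=x_0^2\big(x_1^{d-2}+x_2^{d-2}+x_3^{d-2}\big).\]

\begin{theorem}[Failure at first order]\label{Thm:Fermat}
Let $\gamma\in V(\beta)$ be a non-zero rational class.
Then $\gamma$ is a rational combination of planes and is Hodge along $X_\eps(G)$, but it does not lift to $X_\eps(G)$.
\end{theorem}

\begin{proof}
The first claim is (F3).
For a unit $u$ with $0<u<d$, the space $V_{u\beta}$ is spanned by the class of
\[m_u:=(x_0x_4x_5)^{u-1}(x_1x_2x_3)^{d-u-1},\]
which has degree $3d-6$.
For $i\in\{1,2,3\}$, the exponents of $x_0$ and $x_i$ in $x_0^2x_i^{d-2}m_u$ add up to $2d-2$.
One of them is therefore at least $d-1$, and $m_uG\in J_F$.
By Lemma \ref{Lem:Test}(1), $\gamma$ is Hodge along $X_\eps(G)$.

Now take $P:=x_0^{d-6}$.
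The monomials of $PG^3$ are
\[x_0^d\,\big(x_1^{e_1}x_2^{e_2}x_3^{e_3}\big)^{d-2},\qquad e_1+e_2+e_3=3,\]
with characters $(1,1-2e_1,1-2e_2,1-2e_3,1,1)$.
By (F1), such a monomial pairs to zero with $\gamma$ unless its character is a multiple of $\beta$.
The last entry forces this multiple to be $\beta$ itself.
Then $2(e_i-1)\equiv0$ modulo $d$, so $e_1=e_2=e_3=1$ because $d>4$.
The corresponding monomial is $x_0^dm_1$, and it has coefficient $6$.
By \eqref{Eq:Red},
\[\langle\gamma,[PG^3]\rangle=6\,\langle\gamma,[x_0^dm_1]\rangle=\tfrac2d\,\langle\gamma,[m_1]\rangle.\]
This is non-zero by (F1) and (F2).
Lemma \ref{Lem:Test}(2) completes the proof.
\end{proof}

\begin{corollary}[Failure over a reduced base]\label{Cor:Axes}
Consider the family
\[x_0^d+\cdots+x_5^d+x_0^2\big(t_1x_1^{d-2}+t_2x_2^{d-2}+t_3x_3^{d-2}\big)=0\]
over the reduced curve $Z:=\Spec\,\C[[t_1,t_2,t_3]]/(t_1t_2,t_1t_3,t_2t_3)$.
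Over each of the three branches of $Z$, the class $\gamma$ extends as a combination of planes, and $\tg\in\Fil^2$ over $Z$.
However, $\gamma\neq\ch_2(z|_X)$ for every $z\in K_0(\X_Z)_\Q$.
\end{corollary}

\begin{proof}
Let $\{i,j,l\}=\{1,2,3\}$.
Over the $i$-th branch, the equation is a sum of three binary forms, in $(x_0,x_i)$, $(x_4,x_j)$ and $(x_5,x_l)$.
By (F3), $\gamma$ is a combination of the planes attached to this pairing.
These planes extend over the branch by Hensel's lemma.
So $\tg\in\Fil^2$ on each branch, and hence on $Z$ since $Z$ is reduced.
Finally, the map $t_1,t_2,t_3\mapsto\eps$ pulls the family back to $X_\eps(G)$, and Theorem \ref{Thm:Fermat} applies.
\end{proof}

\section{Semiregular representatives}\label{Sec:SR}

In this section we prove Theorem \ref{Thm_D}.
We construct a family of sextics whose very general member has only one primitive Hodge class up to scalars (\S\ref{ss:Fam}).
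We then find a direction in which this class stays Hodge without being locked (\S\ref{ss:Dir}).
Semiregular objects would have to deform in that direction (\S\ref{ss:SR}).

\subsection{Covers of cubic $4$-folds}\label{ss:Fam}

Let $f_0:=y_0^3+\cdots+y_5^3$.
For a cubic form $f$ in a small ball around $f_0$, consider the smooth $4$-folds
\[C_f:=\{f=0\},\qquad X_f:=\{F_f=0\},\qquad F_f:=f(x_0^2,\dots,x_5^2),\]
and the finite map $\pi:X_f\to C_f$ given by $y_i=x_i^2$.
We identify the cohomology groups for different $f$ by parallel transport.
We write $P(x^2)$ for $P(x_0^2,\dots,x_5^2)$.
Since $\pi^*\omega$ is a non-zero constant times $x_0\cdots x_5\,\omega$, we have, up to that constant,
\begin{equation}\label{Eq:Pull}
\pi^*[P]=[x_0\cdots x_5\,P(x^2)].
\end{equation}

By (F2) for the Fermat cubic, there is a rational class
\[\delta=[P_0]\in H^4_\prim(C_{f_0},\Q),\qquad P_0=a\,y_0y_1y_2+a'\,y_3y_4y_5,\quad aa'\neq0.\]
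On $C_f$ we have $\Fil^3H^4=\C\cdot[1]$.
So the locus where $\delta$ is a Hodge class is
\[D:=\{f:\langle\delta,[1]\rangle=0\}.\]
The differential of this equation at $f_0$ is $g\mapsto-2\langle\delta,[g]\rangle$.
By (F1), it is non-zero on $y_0y_1y_2$ and $y_3y_4y_5$, and zero on all other cubic monomials.
Hence, after shrinking, $D$ is a connected smooth hypersurface.
Its tangent space $T_{f_0}D$ is spanned by those other monomials and by a form
\[g_0=c\,y_0y_1y_2+c'\,y_3y_4y_5,\qquad cc'\neq0.\]

Put $\gamma:=\pi^*\delta\neq0$.
For $f\in D$, this class is algebraic on $X_f$, because the Hodge conjecture holds for cubic $4$-folds \cite{Zuc}.
By \eqref{Eq:Pull}, on the Fermat sextic $X_{f_0}$ it is a combination, with non-zero coefficients, of the classes of
\[m:=(x_0x_1x_2)^3x_3x_4x_5\qquad\text{and}\qquad m':=x_0x_1x_2(x_3x_4x_5)^3.\]
Their characters are $(4,4,4,2,2,2)$ and $(2,2,2,4,4,4)$.

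\begin{lemma}[Constant substructures]\label{Lem:Const}
Let $\Lambda\subseteq H^4_\prim(X_{f_0},\Q)$ be a subspace that is a Hodge substructure for every $f\in D$, with Hodge decomposition independent of $f$.
Then $\Lambda\subseteq\Q\gamma$.
\end{lemma}

\begin{proof}
We may assume that $\gamma\in\Lambda$.
By (G1) and (G3), the spaces $\Lambda^{4,0}$, $\Lambda^{3,1}$, $\Lambda^{2,2}$ embed in degrees $0$, $6$, $12$ of the ring $\C[x]/(x_0^5,\dots,x_5^5)$.
Their images are annihilated by $g(x^2)$ for all $g\in T_{f_0}D$.
These multipliers include the monomials
\begin{enumerate}
\item[(i)] $x_i^2x_j^2x_l^2$, for all triples $\{i,j,l\}$ other than $\{0,1,2\}$ and $\{3,4,5\}$;
\item[(ii)] $x_i^2x_l^4$, for all $i\neq l$.
\end{enumerate}
The common annihilator of a set of monomials is spanned by monomials.
So let $x^e$, with $0\leq e_i\leq4$ and of degree $0$, $6$ or $12$, be killed by (i) and (ii).
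Put $N:=\{i:e_i\leq2\}$.

By (i), any triple contained in $N$ is $\{0,1,2\}$ or $\{3,4,5\}$. Hence $|N|\leq3$.
On the other hand, $12\geq\deg x^e\geq3(6-|N|)$ gives $|N|\geq2$.
If $e_l=0$ for some $l$, choose $i\in N\setminus\{l\}$; then $x_i^2x_l^4x^e\neq0$, contrary to (ii).
So all $e_l\geq1$, and
\[12\geq\deg x^e\geq3(6-|N|)+|N|.\]
This forces $|N|=3$ and equality throughout. Hence $x^e$ is $m$ or $m'$.

It follows that $\Lambda^{4,0}=\Lambda^{3,1}=0$, so $\Lambda$ has type $(2,2)$, and $\Lambda_\C$ embeds in the span of $m$ and $m'$.
Finally, $g_0(x^2)\,m=c'(x_0\cdots x_5)^3\neq0$.
So the annihilator of $g_0(x^2)$ in this span is a line, and $\dim\Lambda=1$.
\end{proof}

\begin{proposition}[Hodge classes]\label{Prop:Hodge}
Let $Y$ be a smooth projective variety.
For very general $f\in D$, every Hodge class on $X_f\times Y$ is a sum of classes $h^i\otimes\eta$ and $\gamma\otimes\eta$, where the $\eta$ are Hodge classes on $Y$.
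\end{proposition}

\begin{proof}
We have $H^*(X_f,\Q)=\Q[h]\oplus H^4_\prim(X_f,\Q)$.
So it suffices to consider the classes $\kappa\in H^4_\prim(X_f,\Q)\otimes H^{2j}(Y,\Q)$.
There are countably many of them, and each is Hodge on a closed analytic subset of $D$.
Choose $f$ outside all those subsets that are proper.

If $\kappa$ is Hodge at $f$, then it is Hodge on all of $D$.
It then defines a morphism of variations of Hodge structure from a Tate twist of the constant structure $H^{2j}(Y,\Q)^\vee$ to $H^4_\prim$.
The image lies in $\Q\gamma$ by Lemma \ref{Lem:Const}.
So $\kappa=\gamma\otimes\eta$, and $\eta$ is a Hodge class.
\end{proof}

\subsection{An obstructed direction}\label{ss:Dir}

\begin{proposition}[Hodge but not locked]\label{Prop:Dir}
For every $f\in D$ close to $f_0$, there is a sextic form $G_f$ such that $\gamma$ is Hodge along the deformation $F_f+\eps G_f$ of $X_f$, and $\langle\gamma,[G_f^3]\rangle\neq0$.
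\end{proposition}

\begin{proof}
By (G1), we can write $\delta=[P_f]$ on $C_f$, where the cubic form $P_f$ depends continuously on $f\in D$ and $P_{f_0}=P_0$.
Consider the map of vector bundles on $D$
\[\mu_f:\C[y]_2\to(\C[y]/J_f)_5,\qquad Q\mapsto QP_f.\]
At $f_0$, the target is spanned by the six square-free quintic monomials.
Each is proportional to $\mu_{f_0}(y_iy_j)$ for two indices $i\neq j$ that both lie in $\{0,1,2\}$ or both lie in $\{3,4,5\}$.
So $\mu_f$ is surjective near $f_0$, and its kernel is a vector bundle there.

The quadrics $y_0y_3$, $y_0y_4$, $y_0y_5$ lie in $\ker\mu_{f_0}$.
Extend them to continuous sections $Q_1,Q_2,Q_3$ of the kernel, and define
\[G_f:=x_0x_1\,Q_1(x^2)+x_2x_3\,Q_2(x^2)+x_4x_5\,Q_3(x^2).\]
We have $\partial F_f/\partial x_i=2x_i\,(\partial f/\partial y_i)(x^2)$.
Hence $x_0\cdots x_5\,Q(x^2)\in J_{F_f}$ for every $Q\in J_f$.
Applying this to $Q=Q_iP_f$ gives
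\[G_f\cdot x_0\cdots x_5\,P_f(x^2)\in J_{F_f}.\]
By \eqref{Eq:Pull} and Lemma \ref{Lem:Test}(1), $\gamma$ is Hodge along $G_f$.

By continuity, it suffices to check the non-vanishing at $f_0$, where
\[G:=G_{f_0}=x_0^2\,\big(x_0x_1x_3^2+x_2x_3x_4^2+x_4x_5^3\big).\]
The characters occurring in $\gamma$ have even entries.
So only monomials of $G^3$ with all exponents odd can pair non-trivially with $\gamma$.
The exponents of $x_1$, $x_2$, $x_5$ show that the only such monomial is the product of the three terms of $G$.
This product is $x_0^6\,m'$, and it has coefficient $6$.
By \eqref{Eq:Red},
\[\langle\gamma,[G^3]\rangle=6\,\langle\gamma,[x_0^6m']\rangle=\tfrac23\,\langle\gamma,[m']\rangle.\]
This is non-zero, since $[m]$ occurs in $\gamma$ and pairs perfectly with $[m']$.
\end{proof}

\subsection{Non-existence}\label{ss:SR}

A perfect complex $E$ on a smooth projective variety $T$ is {\em semiregular} if the Buchweitz-Flenner map
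\[\sigma_E=(\sigma_q)_q:\Ext^2(E,E)\to\bigoplus_{q\geq0}H^{q+2}(T,\Omega^q_T)\]
is injective.
We only need the first-order case of the semiregularity theorem.
Let $T_\eps$ be the deformation with class $\xi\in H^1(T,T_T)$.
\begin{enumerate}
\item[(S1)] There is a class $\ob_E(\xi)\in\Ext^2(E,E)$ that vanishes if and only if $E$ extends to a perfect complex on $T_\eps$ \cite{HT}. Moreover, $\sigma_q(\ob_E(\xi))=0$ if and only if $\ch_{q+1}(E)$ is Hodge along $\xi$ \cite{BF2,Pri}.
\item[(S2)] Let $Z\subseteq T$ be a local complete intersection of codimension $p$ that is semiregular in Bloch's sense. If $[Z]$ is Hodge along $\xi$, then $Z$ extends to a subscheme of $T_\eps$ that is flat over $\C[\eps]$ \cite[\S\S6--7]{Blo}.
\end{enumerate}
In (S2), the structure sheaf of the extension is a perfect complex, and $\ch_p(\O_Z)=[Z]$.
So $[Z]$ lifts to $T_\eps$.

\begin{theorem}[Non-existence of semiregular representatives]\label{Thm:SR}
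Let $Y$ be a connected smooth projective variety.
For very general $f\in D$ close to $f_0$, the sextic $X:=X_f$ satisfies both assertions of Theorem \ref{Thm_D}.
\end{theorem}

\begin{proof}
Assertion (1) follows from Proposition \ref{Prop:Hodge} for a point and the algebraicity of $\gamma$.

For (2), put $T:=X\times Y$ and $T_\eps:=X_\eps(G_f)\times Y$.
By Propositions \ref{Prop:Hodge} and \ref{Prop:Dir}, {\em every} Hodge class on $T$ is Hodge along $T_\eps$.
Let $\kappa\in H^{2p}(T,\Q)$ be $\ch_p$ of a semiregular complex, or the class of a semiregular local complete intersection.
By (S1) or (S2), $\kappa$ lifts to $T_\eps$.
By Proposition \ref{Prop:Nec}, it is $(t^2)$-locked in the family $\{F_f+tG_f=0\}\times Y$.

Write $\kappa=\gamma\otimes\eta+\kappa'$, where $\eta\in H^{2p-4}(Y,\Q)$ is a Hodge class and $\kappa'\in\Q[h]\otimes H^*(Y,\Q)$.
Suppose that $\eta\neq0$.
Let $l:=\dim Y$ and $n:=l+4$, and choose $\eta'\in H^{l-p+2,\,l-p+2}(Y)$ with $\langle\eta,\eta'\rangle=1$.
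With $\Omega_t:=\Res\big(\omega/(F_f+tG_f)\big)$, the class $\Omega_t\otimes\eta'$ is a section of $\Fil^{n-p+2}H^{2n-2p}$.
It pairs to zero with $\kappa'$, because $\Omega_t$ is primitive.
By Lemma \ref{Lem:Periods},
\[\langle\tg,\Omega_t\rangle=\langle\widetilde\kappa,\Omega_t\otimes\eta'\rangle\in(t^4).\]
But by \eqref{Eq:Taylor} and Proposition \ref{Prop:Dir}, the coefficient of $t^3$ on the left is non-zero.
Hence $\eta=0$.
\end{proof}

\begin{remark}[Scope]
The proof uses the injectivity of $\sigma_E$ only on the image of $\ob_E$, so this weaker form of semiregularity is excluded as well.
It also shows that no member of the family near $f_0$ carries a semiregular complex with $\ch_2\in\Q^\times\gamma+\Q h^2$.
It does not exclude equivariant semiregularity \cite{Per}, nor semiregular representatives at points of the Hodge locus of $\gamma$ outside our family.
\end{remark}

\end{document}
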